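\documentclass[11pt,a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\fM}{\mathfrak M}
\newcommand{\eps}{\varepsilon}

\title{\textbf{Endpoint strong type estimate for the\\ spherical maximal function}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n\geq2$, $p=\frac{n^2+1}{n(n-1)}$ and $q=\frac{n^2+1}{n-1}$. We prove that the spherical means $A_tf$ satisfy
\[
\Big\|\sup_{1\leq t\leq2}|A_tf|\Big\|_{L^q(\R^n)}\leq C_n\|f\|_{L^p(\R^n)}.
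\]
In the plane this is the $L^{5/2}\to L^5$ bound for the circular maximal function. It improves the restricted weak type estimate of S.~Lee and decides the last pair of exponents for this operator. We also obtain the corresponding endpoint for fractal sets of radii, and the maximal estimate for the wave equation at the Strichartz exponent with critical regularity.
\end{abstract}

\section{Introduction and the main statement}
Let $n\geq2$, let $\sigma$ be normalized surface measure on $\mathbb S^{n-1}$, and put
\[
A_tf(x)=\int_{\mathbb S^{n-1}}f(x-ty)\,d\sigma(y),\qquad Mf(x)=\sup_{1\leq t\leq2}|A_tf(x)|.
\]
This paper concerns the pairs $(p,q)$ for which
\begin{equation}\label{eq:problem}
\|Mf\|_{L^q(\R^n)}\leq C\|f\|_{L^p(\R^n)}.
\end{equation}
We write $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$ and $D=-i\nabla$.

The problem is closely tied to the wave equation. At high frequencies $A_t$ is a combination of the propagators $e^{\pm it|D|}$ with a gain of $(n-1)/2$ derivatives, so \eqref{eq:problem} measures how strongly a wave can focus when each point chooses its own time. Estimates of this form also determine the sparse bounds, and through them weighted bounds, for the full spherical maximal operator \cite{Lacey}.

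Stein \cite{Stein76} for $n\geq3$ and Bourgain \cite{B86} for $n=2$ settled the case $p=q$. To describe the general case, let $\mathcal Q$ be the closed convex hull of
\[
Q_1=(0,0),\quad Q_2=\Big(\frac{n-1}n,\frac{n-1}n\Big),\quad Q_3=\Big(\frac{n-1}n,\frac1n\Big),\quad
Q_4=\Big(\frac{n(n-1)}{n^2+1},\frac{n-1}{n^2+1}\Big).
\]
Schlag \cite{Schlag} and Schlag--Sogge \cite{SS} proved that \eqref{eq:problem} holds when $(1/p,1/q)$ is interior to $\mathcal Q$ and fails outside $\mathcal Q$. An example of Stein excludes the closed segment $[Q_2,Q_3]$. Lee \cite{Lee} proved \eqref{eq:problem} at all other boundary points except $Q_4$, where he obtained the restricted weak type bound $L^{p,1}\to L^{q,\infty}$. We know of no later work that decides the strong type at $Q_4$. See \cite{RS2} for a survey of the subject.

The obstacle is a sum over frequencies. At $Q_4$ each dyadic frequency piece of $M$ is bounded, but the norms do not decay. Littlewood--Paley theory cannot simply be applied to the outputs, because the supremum in $t$ destroys their frequency localization. We show that different pieces are nevertheless large on essentially disjoint sets.

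\begin{theorem}\label{thm:main}
Let $n\geq2$, $p=\frac{n^2+1}{n(n-1)}$ and $q=\frac{n^2+1}{n-1}$. Then \eqref{eq:problem} holds for every $f\in L^p(\R^n)$.
\end{theorem}

\begin{corollary}
For $1\leq p,q\leq\infty$, the estimate \eqref{eq:problem} holds if and only if $(1/p,1/q)\in\mathcal Q\setminus[Q_2,Q_3]$.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:main} covers $Q_4$, and the results quoted above cover every other point.
\end{proof}

We prove a more general statement. For $0<\gamma\leq1$, call $E\subset\R$ a \emph{$\gamma$-set} if, for every bounded interval $J$ and every $0<r\leq|J|$, the set $E\cap J$ can be covered by at most $C_E(|J|/r)^\gamma$ intervals of length $r$. Every subset of $\R$ is a $1$-set.

\begin{theorem}\label{thm:fractal}
Let $n\geq2$, let $E\subset(0,\infty)$ be a $\gamma$-set, and put
\begin{equation}\label{eq:pq}
q_\gamma=\frac{n^2-1+2\gamma}{n-1},\qquad p_\gamma=\frac{q_\gamma}n,\qquad \alpha=\frac n{p_\gamma}-\frac n{q_\gamma}.
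\end{equation}
Assume that $E\subset[1,2]$ or that $2\gamma\leq(n-1)^2$. Then every $f\in L^{p_\gamma}(\R^n)$ satisfies
\[
\Big\|\sup_{t\in E}t^\alpha|A_tf|\Big\|_{L^{q_\gamma}(\R^n)}\leq C(n,\gamma,C_E)\|f\|_{L^{p_\gamma}(\R^n)}.
\]
\end{theorem}

Theorem~\ref{thm:main} is the case $E=[1,2]$, $\gamma=1$. For Assouad regular sets $E\subset[1,2]$ of dimension $\gamma$, the pair \eqref{eq:pq} is a vertex of the closure of the type set \cite{AHRS,RS1}. Restricted weak type there is due to Anderson--Hughes--Roos--Seeger \cite{AHRS}, and to Lee--Roncal--Zhang--Zhao \cite{LRZZ} in the remaining planar cases. For $n\geq3$ the theorem includes $E=(0,\infty)$, the scale-invariant operator that goes back to Oberlin \cite{Oberlin}.

\begin{remark}
When $n=2$ and $\gamma>1/2$, our proof requires the radii to stay in a compact subinterval of $(0,\infty)$. We do not decide the scale-invariant version in that case.
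\end{remark}

The same argument applies to the wave propagator itself.

\begin{theorem}\label{thm:wave}
Let $n\geq2$, let $E\subset\R$ be a $\gamma$-set, and put $q=\frac{2(n-1+2\gamma)}{n-1}$ and $s=\frac n2-\frac nq$. Then every Schwartz function $f$ satisfies
\[
\Big\|\sup_{t\in E}|e^{it|D|}f|\Big\|_{L^q(\R^n)}\leq C(n,\gamma,C_E)\|f\|_{\dot H^s(\R^n)}.
\]
\end{theorem}

For $E=\R$ the exponents are $q=\frac{2(n+1)}{n-1}$ and $s=\frac n{n+1}$. Rogers--Villarroya \cite{RV} proved the $H^s\to L^q$ bound above the critical regularity, and Cho--Lee--Li \cite{CLL} reached the critical regularity for other values of $q$. To our knowledge this value of $q$, at which the two necessary conditions meet, was open.

Our method comes from the work of Li, Song, Wang and Wang \cite{LSWW} on a weighted Fourier estimate under a vanishing trace condition. They have to bound a form with kernel $\log|t-u|$, which counts dyadic scales. They replace $|t-u|$ by
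\[
z=|t-u|F(t)^{p/2}F(u)^{p/2},
\]
where $F$ is the normalized norm of the slices of the datum. The added logarithms are separable and cancel. The bound $|\log z|\lesssim z^\eps+z^{-\eps}$ then reduces the form to fractional integration at two neighbouring exponents.

Our logarithm is $k-j$, the number of octaves between two frequencies. We attach to the frequency $2^j$ a quantity $z_j(x)$, built from the dual function and the normalized masses of its time slices. The weights $z_j^{\pm\eps}$ are absorbed by Strichartz type estimates at two neighbouring pairs of exponents. In \cite{LSWW} the separable terms cancel because the trace vanishes. Here the separable term cancels in the difference $\log z_k-\log z_j$, which leaves a positive multiple of $k-j$ and a controllable error. Perturbing exponents in both directions is also the device of Keel--Tao \cite{KT}, and logarithms of the datum appear in a related way in the work of Rochberg--Weiss \cite{RW}.

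\subsection{Organization of the Paper}
Section~2 contains a summation lemma and the known estimates that we use. Section~3 derives mixed norm bounds at a single frequency. Section~4 carries out the renormalization and sums over frequencies; this is the new part of the argument. Section~5 proves the theorems and passes from Schwartz functions to $L^p$.

\subsection{AI usage}
This paper was written by an AI system and has not been independently refereed.

\section{Preliminaries}
Fix $0<\gamma\leq1$ and set
\[
\kappa=n-1+2\gamma.
\]
For $j,m\in\Z$ let $I_{j,m}=[m2^{-j},(m+1)2^{-j})$ and $\cD_j=\{I_{j,m}:m\in\Z\}$. Let $I_j(t)$ be the member of $\cD_j$ containing $t$. Call $N\subset\Z$ \emph{thin} if
\[
\#\{m\in N:|m-t|\leq r\}\leq C_0r^\gamma\qquad(t\in\R,\ r\geq1).
\]
If $E$ is a $\gamma$-set, then
\[
N_j=\{m\in\Z:I_{j,m}\cap E\neq\emptyset\}
\]
is thin with $C_0\lesssim C_E$, and for $j<k$ and $I\in\cD_j$,
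\begin{equation}\label{eq:children}
\#\{I'\in\cD_k:\ I'\subset I,\ I'\cap E\neq\emptyset\}\lesssim2^{\gamma(k-j)}.
\end{equation}
Implicit constants depend only on $n,\gamma,C_E,C_0$, the exponents and fixed cutoffs. We write $\|v_m\|_{\ell^a(N;L^b)}=(\sum_{m\in N}\|v_m\|_{L^b(\R^n)}^a)^{1/a}$.

The first lemma is a standard step in proofs of refined Strichartz inequalities; compare \cite{KV}.

\begin{lemma}[Summation]\label{lem:sum}
Let $2<q<\infty$ and $\eta>0$. Suppose that $u_j\geq0$, $j\in\Z$, satisfy $\|u_j\|_q\leq c_j$ and $\|u_ju_k\|_{q/2}\lesssim2^{-\eta|j-k|}c_jc_k$. Then $\|\sum_ju_j\|_q^q\lesssim_\eta\sum_jc_j^q$.
\end{lemma}
\begin{proof}
Let $L=\lceil q\rceil$ and $\nu=q/L\leq1$. Then $(\sum u_j)^q\leq(\sum u_j^\nu)^L$. For $j_1\leq\dots\leq j_L$, the H\"older and arithmetic--geometric mean inequalities give
\[
\int\prod_{i=1}^Lu_{j_i}^\nu\leq\|u_{j_1}u_{j_L}\|_{q/2}^\nu\prod_{1<i<L}\|u_{j_i}\|_q^\nu
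\lesssim2^{-\eta\nu(j_L-j_1)}\sum_{i=1}^Lc_{j_i}^q.
\]
Once one index and the difference $h=j_L-j_1$ are fixed, there are at most $(2h+1)^{L-1}$ tuples. Sum over $h\geq0$.
\end{proof}

We now recall three known estimates.

\begin{lemma}[Fractional integration on a thin set]\label{lem:hls}
If $N$ is thin and $2<a<\infty$, then for $F\geq0$,
\[
\sum_{m,m'\in N}(1+|m-m'|)^{-2\gamma/a}F(m)F(m')\lesssim\|F\|_{\ell^{a'}(N)}^2.
\]
\end{lemma}

The kernel lies in $\ell^{a/2,\infty}(N)$ in each variable, uniformly in the other. So this is the weak Young inequality for kernels \cite[Theorem~6.36]{Folland}.

Fix a real radial $\psi\in C_c^\infty(\{1/4<|\xi|<4\})$ with $\psi=1$ on $\{1/2\leq|\xi|\leq2\}$, and put
\[
U(t)=e^{it|D|}\psi(D).
\]

\begin{lemma}[Dispersive estimate]\label{lem:disp}
For $2\leq b\leq\infty$,
\[
\|U(t)\|_{L^{b'}\to L^b}\lesssim(1+|t|)^{-(n-1)(1/2-1/b)}.
\]
The same holds with $\psi^2$ in place of $\psi$.
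\end{lemma}

This follows from stationary phase \cite[Chapter~VIII]{Stein93} and interpolation with the $L^2$ bound.

For the last lemma let $n=2$. Given an arc $\Theta\subset\mathbb S^1$ of length $\theta\leq1$, let $\chi_\Theta$ be a smooth cutoff, homogeneous of degree zero, equal to one on $\Theta$ and supported in the concentric arc of length $3\theta/2$. We take its $k$th angular derivative to be $O(\theta^{-k})$. Put $U_\Theta(t)=U(t)\chi_\Theta(D)$.

\begin{lemma}[Planar sectors]\label{lem:sector}
\textup{(a)} The kernel of $U_\Theta(t)$ has $L^\infty$ norm $O(\theta)$ and $L^1$ norm $O((1+|t|\theta^2)^{1/2})$.

\textup{(b)} Suppose that $\Theta,\Theta'$ have length $\theta$, lie in an arc of length $\pi/4$, and have angular distance between $\theta$ and $2\theta$. Then for $r>10/3$,
\[
\|U_\Theta(t)h\cdot U_{\Theta'}(t)h'\|_{L^{r/2}_{x,t}(\R^3)}\lesssim\theta^{1-6/r}\|h\|_2\|h'\|_2.
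\]
\end{lemma}

For (a), split $\Theta$ into $O(1+\theta|t|^{1/2})$ arcs of length at most $(1+|t|)^{-1/2}$. Each contributes a kernel with bounded $L^1$ norm \cite[Chapter~IX]{Stein93}. Part (b) is Wolff's bilinear cone theorem \cite{Wolff} after Lorentz rescaling, the form in which it is used in \cite{Lee}.

\section{Deductions used in the endpoint argument}
The estimates of this section concern one frequency and are variants of known ones. Lemma~\ref{lem:strichartz} is a mixed norm form of an estimate in \cite{AHRS}. Lemma~\ref{lem:planar} follows the argument of \cite{Lee}, whose fractal version is developed in \cite{LRZZ}. We prove them in the form that we need.

\subsection{The slice bound for $L^2$ data}

\begin{lemma}\label{lem:strichartz}
Let $N$ be thin, $2<a,b<\infty$ and $\frac{2\gamma}a+\frac{n-1}b=\frac{n-1}2$. Then
\[
\|U(m)f\|_{\ell^a(N;L^b)}\lesssim\|f\|_2.
\]
\end{lemma}
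\begin{proof}
Let $(G_m)_{m\in N}$ be a finite family of test functions and put $F(m)=\|G_m\|_{b'}$. Since $(n-1)(1/2-1/b)=2\gamma/a$, Lemma~\ref{lem:disp} gives
\[
|\langle U(m)^*G_m,U(m')^*G_{m'}\rangle|\lesssim(1+|m-m'|)^{-2\gamma/a}F(m)F(m').
\]
By Lemma~\ref{lem:hls}, $\|\sum_mU(m)^*G_m\|_2\lesssim\|F\|_{\ell^{a'}}$. This is the dual of the assertion.
\end{proof}

\subsection{A planar estimate with $p>2$}
We have $p_\gamma\leq2$ exactly when $2\gamma\leq(n-1)^2$. The next lemma is needed only in the remaining case.

\begin{lemma}\label{lem:planar}
Let $n=2$ and $1/2<\gamma\leq1$. There are $p_1>p_\gamma$ and $q_1$, with $\kappa/q_1=1/p_1'$, such that for every $R\geq1$ and every thin $N\subset[R,2R]$,
\[
\|U(m)f\|_{\ell^{q_1}(N;L^{q_1})}\lesssim R^{1/2-1/p_1}\|f\|_{p_1}.
\]
\end{lemma}
\begin{proof}
Consider the open set
\[
\Omega=\{(p,q):\ 2<p<\infty,\ \ 4<q<\infty,\ \ 3q>5p,\ \ 1/p+1/q>1/2\}.
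\]
It contains $(p_\gamma,q_\gamma)$, because $q_\gamma=2p_\gamma\in(4,5]$. This point lies on the curve $\kappa/q=1/p'$. In this proof, norms of functions of $(m,x)$ are taken on $N\times\R^2$.

For an arc $\Theta$ of length less than $\pi$, let $f_\Theta$ be the sharp Fourier projection of $f$ to the sector over $\Theta$. It is a product of two half-plane projections, so it is uniformly bounded on $L^P$ for each $1<P<\infty$. We may therefore assume that $\widehat f$ is supported in the sector over an arc of length $\pi/4$. Divide that arc dyadically into arcs of length $\theta=2^{-l}\pi/4$, for $0\leq l\leq L=\lceil\frac12\log_2R\rceil$. Put
\[
u=U(m)f,\qquad u_\Theta=U(m)f_\Theta=U_\Theta(m)f_\Theta.
\]
The Whitney decomposition gives $u^2=\sum_{l\leq L}W_l$. Here $W_l$ is the sum of $u_\Theta u_{\Theta'}$ over the pairs of distinct nonadjacent arcs of generation $l$ whose parents are equal or adjacent. In $W_L$ we also include the equal and adjacent pairs of generation $L$.

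\emph{Step 1: one pair.} We claim that for $(p,q)\in\Omega$ and each pair in $W_l$,
\begin{equation}\label{eq:pair}
\|u_\Theta u_{\Theta'}\|_{q/2}\lesssim R^{1-2/p}\,\theta^{2(1/p'-\kappa/q)}\|f_\Theta\|_p\|f_{\Theta'}\|_p.
\end{equation}
Take a nonadjacent pair of distinct arcs. Put $r=2q/p>10/3$ and $v(x,t)=U_\Theta(t)h(x)\,U_{\Theta'}(t)h'(x)$. If $e\in\Theta$, then $|\xi|-e\cdot\xi=O(\theta^2)$ on the supports of both multipliers. Thus $v(x-te,t)$ has time frequencies $O(\theta^2)$, and is reproduced by convolution in $t$ with a Schwartz function of width $\theta^{-2}$. By the Minkowski and Jensen inequalities,
\[
\|v(\cdot,m)\|_{r/2}^{r/2}\lesssim\int_\R\frac{\theta^2}{(1+\theta^2|m-t|)^2}\,\|v(\cdot,t)\|_{r/2}^{r/2}\,dt.
\]
Since $N$ is thin, the sum of this kernel over $m\in N$ is $O(\theta^{2-2\gamma})$. Parts (b) and (a) of Lemma~\ref{lem:sector}, with $R\theta^2\gtrsim1$, now give
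\[
\|v\|_{L^{r/2}(N\times\R^2)}\lesssim\theta^{1-2\kappa/r}\|h\|_2\|h'\|_2,\qquad
\|v\|_{L^\infty(N\times\R^2)}\lesssim R\theta^2\|h\|_\infty\|h'\|_\infty.
\]
Bilinear interpolation, with weight $2/p$ on the first bound, yields \eqref{eq:pair}.

For an equal or adjacent pair we have $\theta^{-2}\approx R$ and $\#N\lesssim\theta^{-2\gamma}$. Lemma~\ref{lem:sector}(a) and Young's inequality give $\|u_\Theta\|_q\lesssim\theta^{1/p-\kappa/q}\|f_\Theta\|_p$. Then \eqref{eq:pair} follows from the Cauchy--Schwarz inequality.

\emph{Step 2: one generation.} Put $s=q/2>2$. For fixed $m$, the Fourier transform of $u_\Theta u_{\Theta'}$ is supported where $1/4\leq|\xi|\leq8$ and the direction of $\xi$ is within $O(\theta)$ of $\Theta$. These sets admit smooth cutoffs with bounded overlap whose kernels are uniformly in $L^1$. Interpolating between $\ell^2(L^2)\to L^2$ and $\ell^1(L^\infty)\to L^\infty$, as in \cite[Lemma~6.1]{TVV}, and then using Minkowski's inequality in $m$, we obtain
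\[
\|W_l\|_s\lesssim\Big(\sum\|u_\Theta u_{\Theta'}\|_s^{s'}\Big)^{1/s'}.
\]
Define $P$ by $1/P=\frac q2(\frac1p+\frac1q-\frac12)$. Then $2<P<\infty$. The map $f\mapsto(f_\Theta)_\Theta$ is bounded from $L^2$ to $\ell^2(L^2)$ and from $L^P$ to $\ell^\infty(L^P)$. Interpolation with weight $2/q$ on the second bound shows that it maps $L^p$ to $\ell^{2s'}(L^p)$. Each arc occurs in $O(1)$ pairs, so \eqref{eq:pair} gives
\begin{equation}\label{eq:generation}
\|W_l\|_{q/2}\lesssim B\,2^{-2l(1/p'-\kappa/q)},\qquad B=R^{1-2/p}\|f\|_p^2.
\end{equation}

\emph{Step 3: all generations.} We use Bourgain's summation argument \cite{B85}. Let $(p,q)\in\Omega$ satisfy $\kappa/q=1/p'$. Choose $\eta>0$ so small that $(p,q_\pm)\in\Omega$, where $1/q_\pm=1/q\pm\eta$. By \eqref{eq:generation},
\[
\|W_l\|_{q_\pm/2}\lesssim B2^{\pm2\kappa\eta l}.
\]
Given $\lambda>0$, define $l_0\in\R$ by $\lambda=B2^{-2\kappa l_0/q}$. Sum the terms with $l\leq l_0$ in $L^{q_+/2}$ and the others in $L^{q_-/2}$. Chebyshev's inequality gives
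\[
|\{|u|^2>\lambda\}|\lesssim\sum_\pm\big(B2^{\pm2\kappa\eta l_0}/\lambda\big)^{q_\pm/2}=2\cdot2^{\kappa l_0}=2(B/\lambda)^{q/2}.
\]
Thus $f\mapsto u$ has weak type $(p,q)$, with norm $O(R^{1/2-1/p})$, on an open part of the curve containing $(p_\gamma,q_\gamma)$. Since $p<q$ there, the Marcinkiewicz theorem gives the strong type on the same part, with the same power of $R$. Choose $p_1$ slightly larger than $p_\gamma$.
\end{proof}

\subsection{The neighbouring exponents}
For a given $q$ and a small real number $\delta$, define
\begin{equation}\label{eq:ab}
\frac1{a_\delta}=\frac1q+(n-1)\delta,\qquad\frac1{b_\delta}=\frac1q-2\gamma\delta.
\end{equation}
Then $2\gamma/a_\delta+(n-1)/b_\delta=\kappa/q$ for every $\delta$.

\begin{proposition}\label{prop:mixed}
Let $N$ be thin and $\kappa/q=(n-1)/p'$. Assume one of the following.
\begin{enumerate}
\item[\textup{(i)}] $1<p\leq2$.
\item[\textup{(ii)}] $n=2$, $\gamma>1/2$, $p=p_\gamma$, and $N\subset[R,2R]$ for some $R\geq1$.
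\end{enumerate}
Then there is $\eps>0$, depending only on $n,\gamma,p$, such that for $|\delta|\leq\eps$,
\begin{equation}\label{eq:mixed}
\big\|(1+|m|)^{(n-1)(1/p-1/2)}\,U(m)f\big\|_{\ell^{a_\delta}(N;L^{b_\delta})}\lesssim\|f\|_p.
\end{equation}
\end{proposition}
\begin{proof}
In case (i) put $(p_1,q_1)=(1,\infty)$. In case (ii) take $(p_1,q_1)$ from Lemma~\ref{lem:planar}. By Lemma~\ref{lem:disp} or Lemma~\ref{lem:planar}, the estimate \eqref{eq:mixed} holds with $(p,a_\delta,b_\delta)$ replaced by $(p_1,q_1,q_1)$. Define $\vartheta\in[0,1)$ and $a,b$ by
\[
\Big(\frac1p,\frac1{a_\delta},\frac1{b_\delta}\Big)=(1-\vartheta)\Big(\frac12,\frac1a,\frac1b\Big)+\vartheta\Big(\frac1{p_1},\frac1{q_1},\frac1{q_1}\Big).
\]
The relation $2\gamma/a+(n-1)/b=(n-1)/p'$ is affine in the reciprocal exponents. It holds for the first and last triples, hence also for $(2,a,b)$. When $\delta=0$ we get $a=b=2\kappa/(n-1)\in(2,\infty)$, so Lemma~\ref{lem:strichartz} applies to $(a,b)$ for all small $\delta$.

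The exponent of the weight in \eqref{eq:mixed} is affine in $1/p$ and vanishes at $p=2$. Complex interpolation in mixed norms \cite{BP}, with the weight raised to a complex power, proves \eqref{eq:mixed}.
\end{proof}

\section{The endpoint sum over frequencies}
The following proposition uses only the two neighbouring estimates and the counting bound \eqref{eq:children}.

\begin{proposition}\label{prop:key}
Let $E$ be a $\gamma$-set and $2<q<\infty$. Let $\eps>0$ be so small that $\kappa\eps q'\leq1$ and the exponents $a_{\pm\eps},b_{\pm\eps}$ in \eqref{eq:ab} lie in $(1,\infty)$. Suppose that $v_{j,m}\geq0$, for $j\in\Z$ and $m\in N_j$, are measurable functions with
\begin{equation}\label{eq:hyp}
\|v_{j,m}\|_{\ell^{a_\delta}(N_j;L^{b_\delta})}\leq2^{2\gamma n\delta j}c_j\qquad\text{for }\delta=\pm\eps.
\end{equation}
Let $t:\R^n\to E$ be measurable, and put $u_j(x)=v_{j,m}(x)$ when $t(x)\in I_{j,m}$. Then
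\[
\Big\|\sum_{j\in\Z}u_j\Big\|_q\lesssim\Big(\sum_{j\in\Z}c_j^q\Big)^{1/q},
\]
with a constant independent of the function $t$.
\end{proposition}

Indices with $c_j=0$ may be discarded. We keep the hypotheses of the proposition for the rest of this section.

\subsection{The data-dependent renormalization}
Let $g\geq0$ with $\|g\|_{q'}=1$. For an interval $I$, set
\[
\rho=g^{q'},\qquad X_I=\{x:t(x)\in I\},\qquad\mu(I)=\int_{X_I}\rho\,dx.
\]
Thus $\mu(I)$ is the normalized mass of the time slice over $I$, and $\sum_{I\in\cD_j}\mu(I)=1$ for each $j$. Write $\mu_j(x)=\mu(I_j(t(x)))$. For almost every $x$ with $g(x)>0$, all the numbers $\mu_j(x)$ are positive. The integrals against $g$ or $\rho$ below are taken over this set. Define
\begin{equation}\label{eq:z}
z_j(x)=\Big(\frac{2^{jn}}{\rho(x)}\Big)^{2\gamma}\mu_j(x)^\kappa.
\end{equation}

To see what $z_j$ measures, take $\gamma=1$. Let $g$ be constant on a tube of length $r$ and width $(2^{-j}r)^{1/2}$, along which $t(x)$ increases at unit speed. These tubes are the standard examples at frequency $2^j$, and $z_j\approx1$ on each of them. The next lemma shows that there is a gain whenever $z_j$ is far from one. It is the counterpart of the logarithmic Hardy--Littlewood--Sobolev inequality in \cite{LSWW}.

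\begin{lemma}\label{lem:renorm}
For each $j$ and for $\delta=\pm\eps$,
\begin{equation}\label{eq:renorm}
\int u_j\,g\,z_j^{-\delta}\,dx\leq c_j.
\end{equation}
In particular $\|u_j\|_q\leq c_j$.
\end{lemma}
\begin{proof}
Write $a=a_\delta$ and $b=b_\delta$. By \eqref{eq:ab},
\[
\frac1{b'}=\frac1{q'}+2\gamma\delta,\qquad\frac1{a'}=\frac1{b'}-\kappa\delta.
\]
Let $I\in\cD_j$ with $\mu(I)>0$. On $X_I$ we have
\[
g\,z_j^{-\delta}=2^{-2\gamma n\delta j}\mu(I)^{-\kappa\delta}\rho^{1/b'},
\]
and therefore
\[
\|g\,z_j^{-\delta}\|_{L^{b'}(X_I)}=2^{-2\gamma n\delta j}\mu(I)^{1/a'}.
\]
H\"older's inequality in $x$ and then in $m$, together with \eqref{eq:hyp}, gives
\[
\int u_j\,g\,z_j^{-\delta}\,dx\leq2^{-2\gamma n\delta j}\sum_{m\in N_j}\|v_{j,m}\|_b\,\mu(I_{j,m})^{1/a'}
\leq c_j\Big(\sum_{m}\mu(I_{j,m})\Big)^{1/a'}=c_j.
\]
Since $z_j^\eps+z_j^{-\eps}\geq2$, the two cases of \eqref{eq:renorm} imply $\int u_jg\leq c_j$. Taking the supremum over $g$ proves the last assertion.
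\end{proof}

\subsection{Cancellation of the separable term}
The logarithm of \eqref{eq:z} contains the term $-2\gamma\log\rho(x)$, on which we have no bound. It does not depend on $j$, so it disappears when two frequencies are compared.

\begin{lemma}\label{lem:two}
Put $\eta=\gamma(n+1-2\gamma)\eps/3>0$. Then for $j<k$,
\[
\Big\|\min\Big(\frac{u_j}{c_j},\frac{u_k}{c_k}\Big)\Big\|_q\lesssim2^{-\eta(k-j)}.
\]
\end{lemma}
\begin{proof}
Fix $g$ as above and let
\[
Y(x)=2^{-\gamma(k-j)}\frac{\mu_j(x)}{\mu_k(x)}.
\]
Every interval $I'$ with $\mu(I')>0$ meets $E$. Hence \eqref{eq:children} gives
\begin{equation}\label{eq:Y}
\int Y\rho\,dx=2^{-\gamma(k-j)}\sum_{I\in\cD_j}\mu(I)\,\#\{I'\in\cD_k:I'\subset I,\ \mu(I')>0\}\lesssim1.
\end{equation}
In the quotient $z_k/z_j$ the factor $\rho(x)$ cancels. Since $2n-\kappa=n+1-2\gamma$, we obtain the identity
\[
2^{\gamma(n+1-2\gamma)(k-j)}=z_k\cdot z_j^{-1}\cdot Y^\kappa.
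\]
Raise it to the power $\eps/3$ and bound the geometric mean of three numbers by their sum:
\[
2^{\eta(k-j)}\leq z_k^\eps+z_j^{-\eps}+Y^{\kappa\eps}.
\]
Multiply by $g\min(u_j/c_j,u_k/c_k)$ and integrate. By \eqref{eq:renorm}, used at frequency $k$ and at frequency $j$, the first two terms contribute at most one each. The third contributes at most
\[
\frac{\|u_j\|_q}{c_j}\Big(\int Y^{\kappa\eps q'}\rho\,dx\Big)^{1/q'}\lesssim1.
\]
Here we used Lemma~\ref{lem:renorm}, the bound \eqref{eq:Y}, and Jensen's inequality for the probability measure $\rho\,dx$ with $\kappa\eps q'\leq1$. None of the constants depends on $g$, so duality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
The product of two numbers is the product of their minimum and their maximum. H\"older's inequality and Lemmas~\ref{lem:renorm} and~\ref{lem:two} therefore give
\[
\|u_ju_k\|_{q/2}\lesssim2^{-\eta|j-k|}c_jc_k.
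\]
Apply Lemma~\ref{lem:sum}.
\end{proof}

\section{Assembly of the frequency pieces and general data}
Choose $\varphi\in C_c^\infty(\{1/2\leq|\xi|\leq2\})$ with $\sum_{j\in\Z}\varphi(2^{-j}\xi)=1$ for $\xi\neq0$. For a Schwartz function $f$, put
\[
f_j=\varphi(2^{-j}D)f,\qquad h_j(x)=f_j(2^{-j}x),\qquad w(x)=(1+|x|)^{-n-1}.
\]
The series $\sum_j\widehat f_j$ converges in $L^1$. By the Littlewood--Paley inequality,
\begin{equation}\label{eq:LP}
\Big(\sum_j\|f_j\|_p^q\Big)^{1/q}\lesssim\|f\|_p\qquad(1<p<\infty,\ \ q\geq\max(p,2)).
\end{equation}
Both $A_tf(x)$ and $e^{it|D|}f(x)$ are continuous in $t$. By monotone convergence it suffices to treat finite subsets of $E$, with uniform constants. We may then replace the supremum by the value at a measurable choice $t=t(x)\in E$.

\subsection{The estimates for Schwartz functions}

\begin{proof}[Proof of Theorem~\ref{thm:fractal} for Schwartz $f$]
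Write $p=p_\gamma$ and $q=q_\gamma$. From \eqref{eq:pq} we have $1<p<q$, $q>2$, and
\[
\frac\kappa q=\frac{n-1}{p'},\qquad\alpha=\frac{n-1}p.
\]
For $t>0$, split
\[
A_tf=A_t\sum_{2^jt<1}f_j+\sum_{2^jt\geq1}A_tf_j.
\]
The first term is the convolution of $f$ with a kernel bounded by
\[
Ct^{-n}w(x/t)\lesssim t^{-\alpha}|x|^{\alpha-n}.
\]
Its contribution is thus dominated by $|x|^{\alpha-n}*|f|$. Since $\alpha=n/p-n/q$, the Hardy--Littlewood--Sobolev inequality bounds it in $L^q$ by $C\|f\|_p$.

For the second term recall from \cite[Chapter~VIII]{Stein93} that, for $|\xi|\geq1/4$,
\[
\widehat\sigma(\xi)=\sum_\pm e^{\pm i|\xi|}\beta_\pm(|\xi|),\qquad|\beta_\pm^{(k)}(r)|\lesssim_kr^{-(n-1)/2-k}.
\]
Let $t\in I_{j,m}$ with $m\geq1$, and put $\tau=2^jt\in[m,m+1)$. Then $A_tf_j(x)=(A_\tau h_j)(2^jx)$ and
\[
A_\tau h_j=\sum_\pm K_\pm*U(\pm m)h_j,\qquad\widehat{K_\pm}(\xi)=e^{\pm i(\tau-m)|\xi|}\beta_\pm(\tau|\xi|)\psi(\xi).
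\]
Integration by parts gives $|K_\pm|\lesssim m^{-(n-1)/2}w$, uniformly in $\tau$. Because $\alpha-\frac{n-1}2=(n-1)(\frac1p-\frac12)$, it follows that
\[
t^\alpha|A_tf_j(x)|\lesssim v_{j,m}(x):=2^{-j\alpha}m^{(n-1)(1/p-1/2)}\sum_\pm\big(w*|U(\pm m)h_j|\big)(2^jx).
\]
Set $v_{j,m}=0$ for $m\leq0$.

We apply Proposition~\ref{prop:mixed} with $N=N_j\cap[1,\infty)$. If $2\gamma\leq(n-1)^2$, then $p\leq2$ and case (i) holds. Otherwise $n=2$, $\gamma>1/2$ and $E\subset[1,2]$, so case (ii) holds with $R=\max(2^j,1)$. The minus sign is covered by the identity $U(-m)h=\overline{U(m)\overline h}$. Using $w\in L^1$ and $\|h_j\|_p=2^{jn/p}\|f_j\|_p$, we obtain, for all small $\delta$,
\[
\|v_{j,m}\|_{\ell^{a_\delta}(N_j;L^{b_\delta})}\lesssim2^{j(n/p-\alpha-n/b_\delta)}\|f_j\|_p=2^{2\gamma n\delta j}\|f_j\|_p.
\]
This is \eqref{eq:hyp} with $c_j=C\|f_j\|_p$. Proposition~\ref{prop:key} and \eqref{eq:LP} bound the contribution of the second term by $C\|f\|_p$.
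\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wave}]
Now $q=2\kappa/(n-1)>2$, which corresponds to $p=2$ in Proposition~\ref{prop:mixed}. For $t\in I_{j,m}$ and any $m\in\Z$, the kernel of $e^{i(2^jt-m)|D|}\psi(D)$ is $O(w)$. Hence
\[
|e^{it|D|}f_j(x)|\lesssim v_{j,m}(x):=\big(w*|U(m)h_j|\big)(2^jx).
\]
Case (i) of Proposition~\ref{prop:mixed} gives
\[
\|v_{j,m}\|_{\ell^{a_\delta}(N_j;L^{b_\delta})}\lesssim2^{j(n/2-n/b_\delta)}\|f_j\|_2=2^{2\gamma n\delta j}\,2^{js}\|f_j\|_2.
\]
By Proposition~\ref{prop:key}, the $L^q$ norm of the maximal function is at most
\[
C\Big(\sum_j2^{jsq}\|f_j\|_2^q\Big)^{1/q}\lesssim\|f\|_{\dot H^s}.\qedhere
\]
\end{proof}

\subsection{The passage to $L^p$}

\begin{proof}[Completion of the proofs of Theorems~\ref{thm:main} and~\ref{thm:fractal}]
Put $\fM f=\sup_{t\in E}t^\alpha|A_tf|$, $p=p_\gamma$ and $q=q_\gamma$. Uniform approximation and Fatou's lemma extend the estimate from $C_c^\infty$ to $C_c$. Monotone convergence then extends it to nonnegative lower semicontinuous functions.

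Let $f$ be a Borel representative of an element of $L^p$. Choose $\phi_k\in C_c^\infty$ with $\|f-\phi_k\|_p<2^{-k}$. By the Vitali--Carath\'eodory theorem there are lower semicontinuous functions $G_k\geq|f-\phi_k|$ with $\|G_k\|_p<2^{-k}$. Then $\sum_k\|\fM G_k\|_q<\infty$, so $\fM G_k\to0$ almost everywhere. At almost every $x$, all the means $A_tf(x)$ with $t\in E$ therefore converge absolutely, and
\[
|\fM f(x)-\fM\phi_k(x)|\leq\fM G_k(x)\longrightarrow0.
\]
Thus $\fM f$ is measurable, and Fatou's lemma gives $\|\fM f\|_q\lesssim\|f\|_p$. This proves Theorem~\ref{thm:fractal}. Taking $E=[1,2]$ and $\gamma=1$ proves Theorem~\ref{thm:main}.
\end{proof}

\end{document}
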